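\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Div}{div}

\title{The symplectic curvature flow near a Lagrangian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n\ge8$ containing a Lagrangian sphere or, more generally, a Lagrangian spherical space form. For every small $T>0$, we construct an $\omega$-compatible almost complex structure whose symplectic curvature flow becomes singular exactly at time~$T$. The singularity is modelled on Stenzel's metric, and we determine its blow-up rate. This disproves, in all dimensions $2n\ge8$, the conjecture of Streets and Tian that the maximal existence time of the flow is determined by cohomology. The counterexamples include complex projective spaces and Calabi--Yau manifolds.
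\end{abstract}

\section{Introduction}

A basic question about the symplectic curvature flow is whether it can become singular before cohomology forces it to. We show that it can. We first recall where the question comes from.

Let $M$ be a closed manifold of dimension $2n$. An almost K\"ahler structure on $M$ consists of a symplectic form $\omega$ and an almost complex structure $J$ such that $g=\omega(\cdot,J\cdot)$ is a Riemannian metric. Write $\rho$ for the Ricci form of the Chern connection, normalized so that $[\rho]=2\pi c_1(M)$. For a symmetric 2-tensor $h$, put $h^-=\frac12(h-h(J\cdot,J\cdot))$. The symplectic curvature flow of Streets and Tian~\cite{ST14} is the system
\begin{align}\label{SCF}
\frac{\partial\omega}{\partial t}=-2\rho,\qquad
\Big(\frac{\partial g}{\partial t}\Big)^-=-2\Ric^-
\end{align}
for a family of almost K\"ahler structures. The $J$-invariant part of $\partial_tg$ is determined by $\partial_t\omega$ and compatibility; see~\cite{LW17} for the formulation in terms of $\omega$ and~$g$. When the initial $J$ is integrable, \eqref{SCF} is the K\"ahler--Ricci flow. Streets and Tian proved short-time existence and uniqueness, and they showed that a solution continues for as long as its curvature is bounded.

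The class of the symplectic form at time $t$ is $[\omega(0)]-4\pi tc_1(M)$. No solution can therefore survive past
\begin{align}\label{Tstar}
T^*=\sup\{t>0:[\omega(0)]-4\pi sc_1(M)\text{ contains a symplectic form for all }s\in[0,t]\}.
\end{align}
For the K\"ahler--Ricci flow, the analogous bound given by the K\"ahler cone is always attained. This is the theorem of Tian and Zhang~\cite{TZ06}, which extends earlier work beginning with Cao's~\cite{Cao85}. In the closing section of~\cite{ST14}, Streets and Tian conjectured that the maximal existence time of~\eqref{SCF} is likewise~$T^*$. In particular, all solutions would be immortal when $c_1(M)=0$.

The known results on long-time behaviour concern special initial data. Locally homogeneous solutions were studied by Pook~\cite{Pook12} and by Lauret and Will~\cite{LW17}. Smith~\cite{Smith13} studied stability near K\"ahler--Einstein structures. To our knowledge, no solution with $T^*=\infty$ on a closed manifold was known to become singular in finite time.

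Our main result is Theorem~\ref{thm_main}. Suppose $n\ge4$ and $(M,\omega)$ contains a Lagrangian submanifold diffeomorphic to a spherical space form. Given an integer $j\ge2$ and any small $T>0$, we produce a solution of~\eqref{SCF} with $\omega(0)=\omega$ whose curvature is comparable to
\begin{align*}
(T-t)^{-j(n-1)/n}
\end{align*}
as $t\to T$. Since $T^*$ is positive and does not depend on $J$, the conjecture fails on every such manifold. Section~\ref{sec_conj} gives explicit examples, including some with $c_1(M)=0$. Our method does not apply in dimensions four and six, and we make no claim about them.

We start from an idea in Pulemotov's paper~\cite{Pul14}. There, the Ricci flow on a domain in a cohomogeneity one manifold is turned into a strictly parabolic system on an interval by means of a DeTurck vector field normal to the orbits. Our manifold need not have any symmetry. However, a neighbourhood of a Lagrangian sphere is always a domain in the cohomogeneity one manifold $T^*S^n$. On this domain, the normal vector field that freezes $\omega$ reduces~\eqref{SCF} to a strictly parabolic system of two equations. That system supplies an approximate solution in which Stenzel's Ricci-flat metric~\cite{Ste93} shrinks to its asymptotic cone. The gauge makes sense without symmetry as well, and we use it to correct the approximate solution to an exact one on all of~$M$.

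The matching of a shrinking stationary solution with an eigenfunction on its cone is due to Herrero and Vel\'azquez~\cite{HV94,Vel94}. Stolarski carried it out for the Ricci flow of doubly warped products~\cite{Sto19}, and his is the closest earlier construction to ours. Stolarski and Su~\cite{SS26} treated a cohomogeneity one Lagrangian mean curvature flow. For recent counterexamples to extension conjectures for other flows, see~\cite{OA26a,OA26b}. Planting a singularity model in a closed manifold by adjusting finitely many modes is the strategy of~\cite{Sto22}. We derive our linear estimate from Liouville theorems, in the manner of Brendle and Kapouleas~\cite{BK17}. The main new analytic ingredient is a Liouville theorem on Stenzel's space for tensors with no symmetry.

\section{Formation of singularities}

From now on, $(M,\omega)$ is a closed symplectic manifold of dimension $2n$. We use the notation
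\begin{align*}
m=n-1,\qquad \alpha=\frac{2n}{n-1}.
\end{align*}

\subsection{The singularity theorem}

\begin{hypothesis}\label{hyp}
We have $n\ge4$, and $M$ contains an embedded Lagrangian submanifold $L$ diffeomorphic to $S^n/\Gamma$. Here, $\Gamma$ is a finite, possibly trivial, subgroup of $O(n+1)$ acting freely on~$S^n$.
\end{hypothesis}

\begin{theorem}\label{thm_main}
Assume Hypothesis~\ref{hyp}. Fix an integer $j\ge2$, an $\omega$-compatible almost complex structure $\hat J$, and a neighbourhood $U$ of $L$. Put $\theta=j(n-1)/n$. For every sufficiently small $T>0$, there is a smooth $\omega$-compatible almost complex structure $J$, equal to $\hat J$ outside $U$, such that the solution of~\eqref{SCF} starting at $(\omega,J)$ has the following properties:
\begin{enumerate}
\item
Its maximal interval of existence is $[0,T)$.
\item
For some $C>0$ and all $t$ close to $T$,
\begin{align*}
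C^{-1}(T-t)^{-\theta}\le\max_M|\Rm(g(t))|\le C(T-t)^{-\theta}.
\end{align*}
\item
With suitable base points, the manifolds $(M,(T-t)^{-\theta}g(t))$ converge smoothly, as $t\to T$, to $T^*S^n/\Gamma$ with a Stenzel metric.
\end{enumerate}
\end{theorem}

\begin{remark}
The restriction $n\ge4$ is equivalent to $\alpha<n-1$. It says that Stenzel's metric approaches its cone at the slower of the two rates allowed by the linearized equation~\eqref{lin_u} below. We fix the number $\nu=17/6$ throughout. For all $n\ge4$,
\begin{align}\label{nu}
2<\alpha<\nu<n-1,\qquad 2\alpha-\nu>1,\qquad \theta=2j/\alpha>1.
\end{align}
\end{remark}

\subsection{The modified flow and its reduction}

We identify symmetric 2-tensors with endomorphisms by means of the metric. Our conventions are $\Div h=\sum(\nabla_{e_i}h)e_i$ and, on a Ricci-flat manifold, $\Delta_L=\nabla^*\nabla-2\mathring R$. If $\omega$ is fixed and $J$ varies among compatible structures, then
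\begin{align}\label{Mohsen}
\dot\rho=\tfrac12\,d(\Div\dot J)^\flat.
\end{align}
This is Mohsen's formula, which underlies the moment map picture of~\cite{Don97}. A proof is given in~\cite{Ver20}.

By a \emph{background} we mean a family of almost K\"ahler structures $(\omega_t,\bar J,\bar g)$, together with 1-forms $\bar A$ depending on $t$, such that
\begin{align}\label{background}
\partial_t\omega_t=-2\rho(\omega_t,\bar J)+2\,d\bar A.
\end{align}
Let $\mathcal S$ be the bundle over space-time of $\bar g$-symmetric endomorphisms that anticommute with $\bar J$. A section $h$ of $\mathcal S$ defines the $\omega_t$-compatible structures $J_s=\bar Je^{sh}$, with metrics $g_s=\bar g(e^{sh}\cdot,\cdot)$. Write $J=J_1$ and $g=g_{s}|_{s=1}$. Define a 1-form $A$ and a vector field $W$ by
\begin{align*}
A=\bar A+\frac12\int_0^1g_s(\Div_{g_s}\partial_sJ_s,\cdot)\,ds,\qquad \iota_W\omega_t=2A.
\end{align*}
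The map $e^{h/2}$ is a complex linear isometry from $(TM,g,J)$ to $(TM,\bar g,\bar J)$. Hence
\begin{align*}
\mathcal E(h)=\big(\partial_tg+2\Ric(g)-\mathcal L_Wg\big)^-(e^{-h/2}\cdot,e^{-h/2}\cdot)
\end{align*}
is a section of $\mathcal S$. The anti-invariant part here is taken with respect to~$J$. We denote by $\mathcal P$ the linearization of $\mathcal E$ at $h=0$.

\begin{lemma}\label{lem_gauge}
If $\mathcal E(h)=0$ on a closed manifold, then the pullback of $(\omega_t,J)$ by the flow of $-W$ solves~\eqref{SCF}. The operator $\mathcal P$ equals $\partial_t+\nabla^*\nabla$ up to terms of lower order. If the background is static, K\"ahler and Ricci-flat, with $\bar A=0$, then $\mathcal P=\partial_t+\Delta_L$.
\end{lemma}

\begin{proof}
Formulas~\eqref{Mohsen} and~\eqref{background} give $\partial_t\omega_t=-2\rho(\omega_t,J)+\mathcal L_W\omega_t$. This proves the first assertion. Sections of $\mathcal S$ are traceless, so the linearization of $2\Ric$ is $\Delta_Lh+\mathcal L_{\Div h}\bar g$, with $\Delta_L$ the Lichnerowicz Laplacian. The linearization of $W$ is $-\bar J\Div(\bar Jh)$, which differs from $\Div h$ by a contraction of $\nabla\bar J\otimes h$. The two Lie derivatives therefore cancel to leading order. In the K\"ahler case they cancel exactly, and $\Delta_L$ preserves~$\mathcal S$.
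\end{proof}

We now look for backgrounds of cohomogeneity one on $X=T^*S^n$. Write a nonzero covector at $q\in S^n$ as $xv$, with $x>0$ and $|v|=1$. Complete $q,v$ to an orthonormal frame $q,v,e_1,\dots,e_m$ of $\mathbb R^{n+1}$, and set
\begin{align*}
\eta=\langle v,dq\rangle,\qquad\phi_i=\langle e_i,dq\rangle,\qquad\psi_i=\langle e_i,dv\rangle.
\end{align*}
The canonical symplectic form is $\omega=d(x\eta)=dx\wedge\eta+x\sum\psi_i\wedge\phi_i$. Any functions $u(x,t)$ and $f(x,t)>0$ define an $O(n+1)$-invariant compatible metric
\begin{align}\label{ansatz}
\frac{dx^2}{f}+f\eta^2+xe^u\sum\phi_i^2+xe^{-u}\sum\psi_i^2
\end{align}
on the complement $X_0$ of the zero section. The choice $u=0$ and $f=f_0:=2mx/n$ gives the Ricci-flat K\"ahler cone metric $g_0$ of the ordinary double point. Its radial function is $r=(2nx/m)^{1/2}$.

Let $Z$ be the vector field generating the flow $\dot q=v$, $\dot v=-q$. Then $\eta(Z)=1$. Keeping the $e_i$ constant along this flow, we have
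\begin{align}\label{Reeb}
\mathcal L_Z\phi_i=\psi_i,\qquad\mathcal L_Z\psi_i=-\phi_i.
\end{align}

\begin{lemma}\label{lem_red}
Put $K=f_x+mf/x-2m\cosh u$. The form $\omega$, the metrics~\eqref{ansatz} and $\bar A=-\frac12K\eta$ constitute a background on $X_0$. The eigenvalues of $\mathcal E(0)$ are $\pm(u_t-\mathcal F_1)$ and $\pm(f_t-\mathcal F_2)/f$, where
\begin{align}\label{reduced}
\mathcal F_1&=fu_{xx}+2mu_x\cosh u+\frac{2m\sinh u}x-\frac{2\sinh2u}f,\notag\\
\mathcal F_2&=fK_x-Kf_x-\frac m2\big(f^2u_x^2-4\sinh^2u\big).
\end{align}
\end{lemma}

\begin{proof}
The involution $v\mapsto-v$ preserves the metric and reverses $J$. Consider a variation of $u$ and $f$. The 1-form $(\Div\dot J)^\flat$ is $O(n+1)$-invariant and odd under the involution, so it is a multiple of $\eta$. Since $JZ=-f\partial_x$, formulas~\eqref{Reeb} yield
\begin{align*}
g(\Div\dot J,Z)=\Div(\dot JZ)-\tfrac12\langle\dot J,\mathcal L_Zg\rangle
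=-x^{-m}(x^m\dot f)_x+2m\dot u\sinh u=-\dot K.
\end{align*}
Both $\rho$ and $K$ vanish for $g_0$. Thus, \eqref{Mohsen} gives $\rho=-\frac12d(K\eta)$. This is~\eqref{background}, and the associated vector field is $W=-K\partial_x$.

The symmetries force the Ricci tensor to be diagonal. Write $a^2=xe^u$, $b^2=xe^{-u}$, $c^2=f$, and let a prime denote $c\,\partial_x$. The eigenvalues of $\Ric$ in the directions of $dx$, $\eta$ and $\phi_i$ are (see~\cite{CGLP03})
\begin{align*}
R_0&=-m\Big(\frac{a''}a+\frac{b''}b\Big)-\frac{c''}c,\qquad
R_c=-\Delta\log c+m\frac{c^4-(a^2-b^2)^2}{2a^2b^2c^2},\\
R_a&=-\Delta\log a+\frac m{a^2}+\frac{a^4-b^4-c^4}{2a^2b^2c^2},
\end{align*}
where $\Delta=x^{-m}\partial_xx^mf\partial_x$. The remaining eigenvalue $R_b$ is obtained by interchanging $a$ and $b$. It follows that
\begin{align*}
R_a-R_b=-\Delta u-\frac{2m\sinh u}x+\frac{2\sinh2u}f,\qquad
R_c-R_0=\frac m{2f}\big(f^2u_x^2-4\sinh^2u\big).
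\end{align*}
The eigenvalues of $\mathcal E(0)$ are $\pm(u_t+R_a-R_b+Ku_x)$ and $\pm(f_t/f+R_c-R_0+Kf_x/f-K_x)$. Substitution completes the proof.
\end{proof}

Stenzel's Ricci-flat K\"ahler metric~\cite{Ste93,CGLP03} is the solution of $K=0$ and $fu_x=-2\sinh u$ given, in terms of a parameter $y>0$, by
\begin{align*}
u=\log\coth y,\qquad f=\frac{dx}{dy},\qquad x^n=\mathrm{const}\int_0^y\sinh^m(2s)\,ds.
\end{align*}
Here, $y$ is the usual radial coordinate on the affine quadric. Since $x$ is a smooth odd function of $y$ with positive derivative, the metric is smooth on $X$. We choose the constant so that $r^\alpha u\to1$ at infinity and denote the result by $g_1$, $u_1$, $f_1$. Its rescalings $g_\epsilon$ correspond to $u_\epsilon(x)=u_1(x/\epsilon^2)$ and $f_\epsilon(x)=\epsilon^2f_1(x/\epsilon^2)$. As $m\ge3$, the integral above is a constant multiple of $e^{2my}(1+O(e^{-4y}))$. Therefore,
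\begin{align}\label{Sten_asym}
u_\epsilon=(\epsilon/r)^\alpha+O\big((\epsilon/r)^{2\alpha}\big),\qquad
\log(f_\epsilon/f_0)=O\big((\epsilon/r)^{2\alpha}\big),\qquad r\ge\epsilon.
\end{align}
These estimates persist after repeated application of $r\partial_r$ and $\epsilon\partial_\epsilon$.

The linearization of the system $u_t=\mathcal F_1$, $f_t=\mathcal F_2$ at the cone is decoupled. Its first equation is
\begin{align}\label{lin_u}
u_t=u_{rr}+\frac{2n-1}ru_r+\frac{\alpha(2n-2-\alpha)}{r^2}u.
\end{align}
The function $r^{-\alpha}P$ solves~\eqref{lin_u} when $P_t=P_{rr}+(2n-1-2\alpha)P_r/r$. We will use the polynomial solution
\begin{align*}
P(r,t)=\sum_{i=0}^jc_ir^{2i}t^{j-i},\qquad c_0=(-1)^j,\qquad
c_{i+1}=\frac{(j-i)c_i}{4(i+1)(i+n-\alpha)}.
\end{align*}
For $t<0$, it satisfies $P(0,t)=|t|^j$.

\subsection{Three lemmas}

In this subsection, $\mathcal S$ is the bundle of anti-invariant symmetric tensors on $(X_0,g_0)$ or on $(X,g_1)$. Its sections are not assumed to have any symmetry, and we call them harmonic if $\Delta_L$ annihilates them. The complexification of $\mathcal S$ splits as $\mathcal S^{2,0}\oplus\mathcal S^{0,2}$. A section of $\mathcal S^{0,2}$ may be regarded as a $T^{1,0}$-valued $(0,1)$-form. Contraction with the parallel holomorphic volume form turns it into an $(n-1,1)$-form. This operation is parallel and injective. It commutes with $\bar\partial$ up to sign and takes $\Delta_L$ to the Hodge Laplacian.

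On the cone, radial parallel transport lets us write
\begin{align*}
\Delta_L=-\partial_r^2-\frac{2n-1}r\partial_r+\frac1{r^2}\mathcal B,
\end{align*}
where $\mathcal B$ is a self-adjoint elliptic operator on the link $\{r=1\}$. A tensor is homogeneous of degree $\xi$ if it is $r^\xi$ times a radially parallel one. Such a section of $\mathcal S$ is harmonic precisely when $\mathcal B$ acts on it as $\xi(\xi+2m)$.

\begin{lemma}\label{lem_cone}
The following statements hold on $(X_0,g_0)$:
\begin{enumerate}
\item
Every eigenvalue of $\mathcal B$ is at least $\alpha^2-4n=-\alpha(2m-\alpha)$.
\item
A harmonic section $H$ of $\mathcal S^{0,2}$ that satisfies $\bar\partial H=0$ and is homogeneous of degree $\xi\in[-n,-\alpha)$ must vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $E=r\partial_r$, so that $\nabla E=\mathrm{Id}$ and $JE=\frac\alpha2Z$. We call a tensor horizontal if its contractions with $E$ and $JE$ vanish.

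Let $H$ be harmonic and homogeneous of complex degree $\xi$, with $-n\le\operatorname{Re}\xi<-1$. We claim that $H$ is horizontal. If a nonzero 1-form of degree $\zeta$ is annihilated by $\nabla^*\nabla$, then $\zeta(\zeta+2m)$ is real and nonnegative, so $\operatorname{Re}\zeta\notin(-2m,0)$. The cone is Ricci-flat, and hence $\nabla^*\nabla\Div H=0$. The degree of $\Div H$ is $\xi-1$, and $n+1<2m$. Thus, $\Div H=0$. Since the curvature tensor vanishes on $E$, we obtain
\begin{align*}
\nabla^*\nabla\big(H(E,\cdot)\big)=2(\mathring RH)(E,\cdot)-2\Div H=0.
\end{align*}
The degree of $H(E,\cdot)$ is $\xi+1$, so this form vanishes too. Anti-invariance gives $H(JE,\cdot)=0$, proving the claim.

Next, let $H$ be a nonzero horizontal section of $\mathcal S^{0,2}$ over the link with
\begin{align*}
\mathcal BH=\beta H,\qquad\mathcal L_{JE}H=i(p-\alpha)H,\qquad p\in\mathbb R.
\end{align*}
We will prove that
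\begin{align}\label{key}
\beta\ge\alpha^2-4n+p^2+2(2-\alpha)p+2m|p|.
\end{align}
The link is a Sasaki--Einstein circle bundle over the quadric $Q=SO(n+1)/(SO(2)\times SO(n-1))$, whose Ricci tensor is $2n$ times its metric. Let $\nabla^Q$ be the Levi-Civita connection of $Q$, lifted to horizontal directions. For horizontal vectors $V$ and $Y$,
\begin{gather*}
(\nabla_VH)(E,Y)=-H(V,Y),\qquad(\nabla_VH)(JE,Y)=-H(JV,Y),\\
\nabla_{JE}H=\mathcal L_{JE}H+2iH.
\end{gather*}
Integration over the link therefore yields
\begin{align}\label{Rayleigh}
\beta\|H\|^2=\big((p+2-\alpha)^2+4\big)\|H\|^2+\|\nabla^QH\|^2-2\langle\mathring RH,H\rangle.
\end{align}

Consider the tensor $k=\sum(\psi_l-i\phi_l)^2$. It is a nondegenerate quadratic form on horizontal $(0,1)$-vectors. By~\eqref{Reeb}, $\mathcal L_{JE}k=-i\alpha k$. Moreover, $\nabla^Qk=0$, because $k$ is invariant and $\nabla^Q$ comes from the canonical connection of the symmetric space~$Q$. Write $H=k(B\cdot,\cdot)$. Then $\mathcal L_{JE}B=ipB$. Thus, $B$ is a section over $Q$ of $\operatorname{End}(T^{0,1}Q)$ twisted by a line bundle whose curvature satisfies $i\Lambda F=2mp$. Since $Q$ is Einstein, the endomorphism bundle contributes nothing to $i\Lambda F$. The identity $\|\nabla^{1,0}B\|^2-\|\nabla^{0,1}B\|^2=\langle i\Lambda F\,B,B\rangle$ now implies
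\begin{align}\label{Nakano}
\|\nabla^QH\|^2\ge2m|p|\,\|H\|^2.
\end{align}

On horizontal vectors at $r=1$, the curvature of the cone is that of $Q$ minus the tensor of constant holomorphic sectional curvature~4. In a unitary frame adapted to $k$, the standard formula for the curvature of the quadric (cf.~\cite{CV60}) shows that it equals
\begin{align*}
R_{a\bar bc\bar d}=(\alpha-2)(\delta_{ab}\delta_{cd}+\delta_{ad}\delta_{cb})-\alpha\,\delta_{ac}\delta_{bd}.
\end{align*}
Consequently, on horizontal elements of $\mathcal S^{0,2}$, the operator $-2\mathring R$ acts as $4\alpha-8-4n$ on the span of $k$ and as $4\alpha-8$ on its orthogonal complement. Together with~\eqref{Rayleigh} and~\eqref{Nakano}, this gives~\eqref{key}.

Suppose $\beta<\alpha^2-4n$ is an eigenvalue of $\mathcal B$. The equation $\xi(\xi+2m)=\beta$ has a root with $-m\le\operatorname{Re}\xi<-\alpha$, so the eigenspace consists of horizontal tensors. It is invariant under conjugation, the decomposition into types and the flow of $JE$. Hence \eqref{key} holds for some $p$. This is impossible because $|2-\alpha|<m$, and statement~1 follows.

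A tensor $H$ as in statement~2 is horizontal. Regard it as a vector-valued form. Cartan's formula and $\bar\partial H=0$ give $\mathcal L_{E+iJE}H=0$. Since $\mathcal L_EH=\xi H$, we have $\mathcal L_{JE}H=i\xi H$. Thus, $p=\xi+\alpha<0$ and
\begin{align*}
\beta=\xi(\xi+2m)=\alpha^2-4n+p^2+2(m-\alpha)p.
\end{align*}
If $H\ne0$, then~\eqref{key} becomes $(m-2)p\ge m|p|$, which is false.
\end{proof}

Statement~1 shows that the degrees of nonzero homogeneous harmonic sections are real and avoid the interval $(\alpha-2m,-\alpha)$. Combined with the one-dimensional Hardy inequality, it also gives
\begin{align}\label{Hardy}
\int_{X_0}\langle\Delta_Lh,h\rangle\ge(m-\alpha)^2\int_{X_0}r^{-2}|h|^2
\end{align}
for compactly supported sections $h$ of $\mathcal S$.

\begin{lemma}\label{lem_ell}
Let $\sigma=r$ on $(X_0,g_0)$ and $\sigma=r+1$ on $(X,g_1)$. On either space, a harmonic section $h$ of $\mathcal S$ with $|h|\le C\sigma^{-\nu}$ is zero.
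\end{lemma}

\begin{proof}
On the cone, expand $h$ in eigensections of $\mathcal B$. Each coefficient is a combination of two distinct powers of $r$. Neither power is $r^{-\nu}$, since $-\nu\in(\alpha-2m,-\alpha)$. All coefficients must therefore vanish.

On $X$, let $H$ be the $(0,2)$-part of $h$. We use the standard asymptotic expansion for elliptic equations on asymptotically conical ends~\cite{LM85}. It gives the following alternative for some $\kappa>0$. Either $H=O(r^{-n-\kappa})$, or $H=H_0+O(r^{\xi-\kappa})$, where $H_0\ne0$ is harmonic on the cone and homogeneous of degree $\xi\in[-n,-\nu]$. The corresponding estimates hold for derivatives. The leading term has no logarithm because $\mathcal B$ is self-adjoint and $-m^2$ is not an eigenvalue.

In the second case, $\xi\le\alpha-2m<-m$. In both cases, then, $H$ decays faster than $r^{-m}$, which is enough to integrate by parts. The associated harmonic $(n-1,1)$-form is thus closed and coclosed. In particular, $\bar\partial H=0$. In the second case, this would give $\bar\partial H_0=0$, contrary to Lemma~\ref{lem_cone}. Hence $H$ is square integrable.

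On an asymptotically conical manifold of dimension $2n$, the space of square integrable harmonic $n$-forms is isomorphic to the image of $H^n_c$ in $H^n$; see~\cite[Theorem~1A]{HHM04}. For $X=T^*S^n$, this image has dimension at most one. A nonzero form of type $(n-1,1)$ and its conjugate are linearly independent, since $n\ne2$. We conclude that $H=0$.
\end{proof}

\begin{lemma}\label{lem_par}
On either space in Lemma~\ref{lem_ell}, let $h$ be a section of $\mathcal S$ defined for $t\le0$. If $\partial_th+\Delta_Lh=0$ and $|h|\le C\sigma^{-\nu}$, then $h=0$.
\end{lemma}

\begin{proof}
Interior estimates give $|\nabla^i\partial_t^lh|\le C_{i,l}\sigma^{-\nu-i-2l}$. Fix $\tau>0$ and an integer $N$ with $\nu+2N>n$. Let $b$ be the $N$th backward difference of $h$ in time with step $\tau$. Then
\begin{align}\label{b_bound}
|\nabla^ib|\le C_i\sigma^{-\nu-i}\min\{1,\sigma^{-2N}\}.
\end{align}
Identify $b$ with the corresponding $(n-1,1)$-form. Its $L^2$ norm is bounded in time, and
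\begin{align*}
\frac d{dt}\|b\|^2=-2\big(\|db\|^2+\|d^*b\|^2\big).
\end{align*}
The vertex of the cone contributes no boundary term because $\nu<n-1$. The right-hand side is integrable over $(-\infty,0]$, so it tends to zero along some sequence $t_i\to-\infty$. By~\eqref{b_bound}, a subsequence of $b(t_i)$ converges locally smoothly and in $L^2$. The limit is closed and coclosed, and it vanishes by Lemma~\ref{lem_ell}. As $\|b\|$ is non-increasing, $b=0$.

At every point, $h(t-l\tau)$ is thus a polynomial in $l\in\mathbb N$. Being bounded, it is constant. Since $\tau$ was arbitrary, $h$ is independent of time, and Lemma~\ref{lem_ell} applies once more.
\end{proof}

These results pass to $X_0/\Gamma$ and $X/\Gamma$ by lifting tensors. We use the notation $x$, $r$, $g_\epsilon$ on the quotients as well.

\subsection{The approximate solution and the linearized equation}

It is convenient to place the singular time at $0$ and work on $[-T,0)$. Unless stated otherwise, constants are independent of the small number~$T$.

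Weinstein's theorem identifies a neighbourhood of $L$ symplectically with a neighbourhood of the zero section in $X/\Gamma$. Choose $r_0>0$ so that $\{r\le5r_0\}$ lies in this neighbourhood and in $U$. Redefine $r$ to be $4r_0$ outside $\{r\le4r_0\}$, so that it becomes a function on $M$. Set
\begin{align*}
\epsilon=|t|^{j/\alpha}=|t|^{\theta/2},\qquad\sigma=r+\epsilon,\qquad\ell=(r^2+|t|)^{1/2}.
\end{align*}
Then
\begin{align}\label{scales}
C^{-1}\ell^\theta\le\sigma\le C\ell.
\end{align}

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to 0 on $[0,1]$ and equal to 1 on $[2,\infty)$. Put $\chi_0=\chi(r/r_0)$ and
\begin{align*}
\tilde u=\chi(r/\epsilon)\,r^{-\alpha}\big(P(r,t)-P(0,t)\big).
\end{align*}
On $\{r\le4r_0\}$, define $\bar g$ by~\eqref{ansatz} with
\begin{align*}
u=(1-\chi_0)(u_\epsilon+\tilde u)+\chi_0r^{-\alpha}P(r,0),\qquad f=(1-\chi_0)f_\epsilon+\chi_0f_0.
\end{align*}
This metric equals $g_\epsilon$ for $r\le\epsilon$, so it is smooth across $L$. It is independent of $t$ for $r\ge2r_0$. Compatible structures are sections of a bundle with contractible fibres. We can therefore extend the metric over the rest of $M$ as a static $\omega$-compatible metric whose almost complex structure is $\hat J$ outside~$U$.

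Since $H^2(L;\mathbb R)=0$, the class $2\pi c_1(M)$ has a representative $\bar\rho$ that vanishes on $\{r\le4r_0\}$. Set
\begin{align*}
\omega_t=\omega-2(t+T)\bar\rho.
\end{align*}
Polar decomposition of $\omega_t$ with respect to the extended metric gives an almost K\"ahler structure $(\omega_t,\bar J,\bar g)$ on $M$. This step changes nothing where $\omega_t=\omega$.

To obtain a background, put $A'=-\frac12(1-\chi(r/2r_0))K\eta$. This form is smooth, as $K=0$ near $L$. The 2-form $\rho(\omega_t,\bar J)-\bar\rho-dA'$ is exact and vanishes for $r\le2r_0$. Take its coexact primitive with respect to a fixed metric on $M$. Because $H^1(L;\mathbb R)=0$, the primitive is exact on $\{r<2r_0\}$. Subtracting the differential of a cut-off potential, we get a primitive $A''$ that vanishes for $r\le r_0$. Then $\bar A=A'+A''$ satisfies~\eqref{background}. On $\{r\le r_0\}$, our background is the one in Lemma~\ref{lem_red}. On $\{r\ge r_0/2\}$, its spatial derivatives and their first two time derivatives are uniformly bounded, by~\eqref{Sten_asym}.

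For $(z,t)\in M\times[-T,0)$ and a small fixed $c>0$, consider the cylinder
\begin{align}\label{cylinder}
B_{\bar g(t)}(z,c\sigma)\times\big([t-c^2\sigma^2,t]\cap[-T,0)\big),\qquad\sigma=\sigma(z,t).
\end{align}
On it, $\sigma$ and $\ell$ vary by bounded factors. After parabolic rescaling by $\sigma$, the backgrounds on these cylinders have uniformly bounded geometry, and $\mathcal P$ has uniformly Lipschitz coefficients. This follows from~\eqref{Sten_asym} and the bounds~\eqref{sizes} below. We write $|\cdot|_{s;z,t}$ for the norm of the parabolic H\"older space $H^{s,s/2}$ of~\cite{LSU68} on the rescaled cylinder. Sections of $\mathcal S$ are treated as endomorphisms, so rescaling does not alter their pointwise norms.

\begin{lemma}\label{lem_error}
The background satisfies $|\mathcal E(0)|_{1/2;z,t}\le C\ell^{4j-2}\sigma^{-2\alpha}$.
\end{lemma}

\begin{proof}
For $r\ge r_0/2$, the assertion is just boundedness. For $r\le3\epsilon$, the metric $g_\epsilon$ is Ricci-flat and has $K=0$. Also, $\partial_tg_\epsilon=O(|t|^{-1})$ and $\tilde u=O(\epsilon^2/|t|)$, together with all rescaled derivatives. The error in this region is therefore $O(|t|^{-1})$, which is the required bound.

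On the region $2\epsilon\le r\le r_0$, use the variable $Y=(u,\log(f/f_0))$ and write the reduced system as $Y_t=\mathcal F(Y)$. By~\eqref{reduced}, $r^2\mathcal F(Y)$ is a smooth function of $Y$, $rY_r$ and $r^2Y_{rr}$. Our background is $Y_\epsilon+\tilde Y$, where $\mathcal F(Y_\epsilon)=0$ and $\tilde Y=(\tilde u,0)$. We have
\begin{align}\label{sizes}
Y_\epsilon=O(\ell^{2j}r^{-\alpha}),\qquad\tilde Y=O(\ell^{2j-2}r^{2-\alpha}).
\end{align}
These bounds survive any number of applications of $r\partial_r$ and up to two of $r^2\partial_t$. Their right-hand sides are bounded by~\eqref{scales}. Taylor's formula and~\eqref{Sten_asym} now give
\begin{align*}
\mathcal F(Y_\epsilon+\tilde Y)&=\mathcal F'(0)\tilde Y+O(\ell^{4j-2}r^{-2\alpha}),\\
\partial_t(Y_\epsilon+\tilde Y)&=(r^{-\alpha}P_t,0)+O(|t|^{2j-1}r^{-2\alpha}).
\end{align*}
Both $r^{-\alpha}P$ and $r^{-\alpha}$ solve~\eqref{lin_u}, so $\mathcal F'(0)\tilde Y=(r^{-\alpha}P_t,0)$. The leading terms cancel. The remainders stay $O(\ell^{4j-2}r^{-2\alpha})$ after applying $r\partial_r$ or $r^2\partial_t$, and Lemma~\ref{lem_red} finishes the proof.
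\end{proof}

We will solve $\mathcal Ph=F$ with $h$ decaying at the singularity. This requires a finite-dimensional choice of initial data, which we describe next. Given a section $h$ on $X_0/\Gamma$ and $t<0$, define
\begin{align*}
(D_th)(r)=e^{-r^2/8}h(|t|^{1/2}r),
\end{align*}
using radial parallel transport. If $\partial_th+\Delta_Lh=0$ and $s=-\log|t|$, then $\zeta(s)=D_th(t)$ satisfies
\begin{align*}
\partial_s\zeta=-\mathcal H\zeta,\qquad\mathcal H=\Delta_L+\frac{r^2}{16}-\frac n2.
\end{align*}
We take the Friedrichs extension of $\mathcal H$ in $L^2$. By~\eqref{Hardy} and the bound $|\Rm(g_0)|\le Cr^{-2}$, its form norm is equivalent to $\|\nabla\zeta\|+\|r^{-1}\zeta\|+\|r\zeta\|$. The form domain embeds compactly in $L^2$, so the spectrum is discrete.

Fix $\delta\in(0,\theta-1)$ so that, for $\gamma=(\theta-1)\nu+\delta$, the number $\gamma/2$ is not an eigenvalue of $\mathcal H$. Let $\Pi$ be the spectral projection for the eigenvalues below $\gamma/2$. Approximating an orthonormal basis of its range, choose a space $\mathcal V$ of smooth compactly supported sections whose orthogonal projection $\Pi'$ satisfies $\|\Pi-\Pi'\|\le1/3$. Then
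\begin{align}
\zeta\in\mathcal V&\quad\Longrightarrow\quad\|(1-\Pi)\zeta\|\le\tfrac12\|\Pi\zeta\|,\label{cone1}\\
\zeta\perp\mathcal V&\quad\Longrightarrow\quad\|\Pi\zeta\|\le\tfrac12\|(1-\Pi)\zeta\|.\label{cone2}
\end{align}
The elements of $D_{-T}^{-1}\mathcal V$ are supported in an annulus $C^{-1}\sqrt T\le r\le C\sqrt T$, and we may view them as tensors on $M$. Let $\mathcal V_T$ be the space of their projections to $\mathcal S$ at time $-T$. On the rescaled annulus, the background converges to the cone as $T\to0$. In particular, $\dim\mathcal V_T=\dim\mathcal V$ for small~$T$.

Introduce the weight and the norms
\begin{align*}
w=\ell^{\theta\nu+\delta}\sigma^{-\nu},\qquad
\|h\|_{\mathcal X}=\sup w^{-1}|h|_{5/2;z,t},\qquad
\|F\|_{\mathcal Y}=\sup\sigma^2w^{-1}|F|_{1/2;z,t}.
\end{align*}
Let $\mathcal Y$ be the Banach space of sections of $\mathcal S$ over $M\times[-T,0)$ with $\|F\|_{\mathcal Y}<\infty$. Let $\mathcal X$ be the Banach space of sections with $\|h\|_{\mathcal X}<\infty$ and $h(-T)\in\mathcal V_T$.

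\begin{proposition}\label{prop_lin}
For small $T$, the operator $\mathcal P:\mathcal X\to\mathcal Y$ is invertible. The norm of its inverse is bounded independently of~$T$.
\end{proposition}

\begin{proof}
Let $0\le S<T$. Consider sections $h$ on the time interval $[-T,-S]$, or $[-T,0)$ if $S=0$, that have finite norm and satisfy
\begin{align}\label{two_point}
h(-T)\in\mathcal V_T,\qquad D_{-S}h(-S)\perp\mathcal V\quad\text{if }S>0.
\end{align}
The second condition makes sense because the elements of $\mathcal V$ have compact support. We will show that, for small $T$,
\begin{align}\label{apriori}
\|h\|_{\mathcal X}\le C\|\mathcal Ph\|_{\mathcal Y}
\end{align}
with $C$ independent of $S$ and $T$. The norms are taken over the interval in question.

All norms on $\mathcal V$ are equivalent, so the rescaled derivatives of $h(-T)$ are controlled by its supremum. Local Schauder estimates on the cylinders~\eqref{cylinder} then give
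\begin{align*}
\|h\|_{\mathcal X}\le C\big(\|\mathcal Ph\|_{\mathcal Y}+\sup w^{-1}|h|\big).
\end{align*}
If~\eqref{apriori} fails, there are $T_i\to0$, numbers $S_i$ and sections $h_i$ obeying~\eqref{two_point} with
\begin{align*}
\sup w^{-1}|h_i|=1,\qquad\|h_i\|_{\mathcal X}\le C,\qquad\|\mathcal Ph_i\|_{\mathcal Y}\to0.
\end{align*}
Choose $(z_i,t_i)$ at which $|h_i|\ge w/2$. Denote the values of $\sigma$, $\ell$, $w$ there by $\sigma_i$, $\ell_i$, $w_i$. After passing to a subsequence, we are in one of three cases.

\emph{Case 1: $\sigma_i^2/T_i\to\infty$.} Then $r(z_i)/\sqrt{T_i}\to\infty$, and $h_i(z_i,-T_i)=0$. At $z_i$, the functions $\sigma$ and $w$ are comparable to $\sigma_i$ and $w_i$ for all times. Integrating the bound on $\partial_th_i$, we find $|h_i(z_i,t_i)|\le CT_i\sigma_i^{-2}w_i$. This contradicts the choice of $(z_i,t_i)$.

\emph{Case 2: $\sigma_i/\ell_i\to0$.} Then $\sigma_i^2/|t_i|\to0$. Translate $t_i$ to zero and rescale parabolically by $\sigma_i$, dilating the fibres of $X/\Gamma$ accordingly. We may assume $\epsilon(t_i)/\sigma_i\to\epsilon_\infty\in[0,1]$. On compact sets, $\ell/\ell_i$ and $\epsilon/\epsilon(t_i)$ tend to 1, while $\tilde u=O(r^2/\ell^2)$ tends to 0. The backgrounds therefore converge to the static metric $g_{\epsilon_\infty}$ with $\bar A=0$. The limit space is $X/\Gamma$ if $\epsilon_\infty>0$ and $X_0/\Gamma$ otherwise. In both cases, the points $z_i$ stay in a compact subset.

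By Lemma~\ref{lem_gauge}, a subsequence of $h_i/w_i$ converges to a solution of $\partial_th+\Delta_Lh=0$ with $|h|\le(r+\epsilon_\infty)^{-\nu}$ and $h(0)\ne0$. If its initial time is finite, its initial value is zero, since $\sqrt{T_i}/\sigma_i\to\infty$. We then extend it by zero to all earlier times. The resulting ancient solution contradicts Lemma~\ref{lem_par}.

\emph{Case 3: $\ell_i\le C\sigma_i$ and $\sigma_i^2\le CT_i$.} Rescale by $\sigma_i$ without translating time. Since $\theta>1$ and $\sigma_i\to0$, the backgrounds converge to the cone, and $r(z_i)/\sigma_i\to1$. The endpoints of the rescaled time intervals converge, along a subsequence, to $t_-\in[-\infty,0)$ and a finite $t_+\in[t_-,0]$. The sections $h_i/w_i$ subconverge to a solution of $\partial_th+\Delta_Lh=0$ with
\begin{align}\label{limit_bound}
|h|+r|\nabla h|\le C(r^2+|t|)^{(\gamma+\nu)/2}r^{-\nu}.
\end{align}
Away from the vertex, they are uniformly Lipschitz in time. Hence $h$ is continuous up to the finite endpoints, and it is nonzero at some negative time. At a finite negative endpoint, the corresponding condition in~\eqref{two_point} passes to the limit.

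Put $\zeta(s)=D_th(t)$. Since $\nu<n-1$, the bound~\eqref{limit_bound} and a cut-off argument show that $\zeta(s)$ lies in the form domain of $\mathcal H$, with locally bounded form norm. We may thus test the equation against eigensections. The component of $\zeta$ with eigenvalue $\lambda$ is a multiple of $e^{-\lambda s}$. Furthermore, \eqref{limit_bound} gives $\|\zeta(s)\|\le Ce^{-\gamma s/2}$.

If $t_-=-\infty$, this bound forces $(1-\Pi)\zeta=0$. If $t_-$ is finite, the inequality in~\eqref{cone1} holds initially and is preserved as $s$ increases. In either event, it holds for all $s$. Similarly, $t_+=0$ forces $\Pi\zeta=0$. If $t_+<0$, the inequality in~\eqref{cone2} holds at the final time and is preserved as $s$ decreases. Both inequalities are therefore valid for all $s$. This means $\zeta=0$, a contradiction.

We have proved~\eqref{apriori}. Taking $S=0$ shows that $\mathcal P$ is injective on $\mathcal X$. Now let $F\in\mathcal Y$ and $S>0$. Every element of $\mathcal V_T$ is the initial value of a unique solution to $\mathcal Ph=F$ on $[-T,-S]$. The terminal condition in~\eqref{two_point} is a square linear system for this element. By~\eqref{apriori}, the homogeneous system has only the trivial solution. Hence there is a solution $h_S$ satisfying~\eqref{two_point}, and $\|h_S\|_{\mathcal X}\le C\|F\|_{\mathcal Y}$. A subsequential limit as $S\to0$ is the required preimage of~$F$.
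\end{proof}

\subsection{The argument for blow-up}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Write $\mathcal E(h)=\mathcal E(0)+\mathcal Ph+\mathcal Q(h)$. We will find a fixed point of the map
\begin{align}\label{fixed}
h\longmapsto-\mathcal P^{-1}\big(\mathcal E(0)+\mathcal Q(h)\big)
\end{align}
in $\mathcal X$. Lemma~\ref{lem_error} and the equality $4j=2\alpha\theta$ give
\begin{align*}
\sigma^2w^{-1}|\mathcal E(0)|_{1/2;z,t}\le C\ell^{(2\alpha-\nu)\theta-2-\delta}\sigma^{\nu+2-2\alpha}.
\end{align*}
By~\eqref{scales}, it suffices to bound the right-hand side for $\sigma=\ell^\theta$ and $\sigma=\ell$. The resulting powers of $\ell$ have exponents
\begin{align*}
2(\theta-1)-\delta\qquad\text{and}\qquad(2\alpha-\nu)(\theta-1)-\delta.
\end{align*}
Both are positive by~\eqref{nu}. Hence $\|\mathcal P^{-1}\mathcal E(0)\|_{\mathcal X}\le C_0$, with $C_0$ independent of~$T$.

Formula~\eqref{scales} also yields $w\le C\ell^\delta$. Let $h\in\mathcal X$. Where $r\le T^{1/4}$, we obtain $|h|\le CT^{\delta/4}\|h\|_{\mathcal X}$. Where $r\ge T^{1/4}$, the initial value of $h$ vanishes, and integration in time gives $|h|\le CT^{1/2}\|h\|_{\mathcal X}$. Interpolating with the bound $|h|_{5/2;z,t}\le C\|h\|_{\mathcal X}$, we get
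\begin{align}\label{small}
|h|_{3/2;z,t}\le\mu(T)\|h\|_{\mathcal X},\qquad\lim_{T\to0}\mu(T)=0.
\end{align}

The expression $\mathcal E(h)$ is a sum of terms linear in $\partial_th$, linear in $\nabla^2h$, or at most quadratic in $\nabla h$, with coefficients depending smoothly on $h$. Thus, on each rescaled cylinder, $\sigma^2\mathcal Q(h)$ is a sum of contractions of
\begin{align*}
h\otimes\partial_th,\quad h\otimes\nabla^2h,\quad\nabla h\otimes\nabla h,\quad h\otimes\nabla h,\quad h\otimes h
\end{align*}
with uniformly controlled smooth functions of $h$. Every product contains a factor to which~\eqref{small} applies. For small $T$ and $h_1,h_2$ in the ball of radius $2C_0$ in $\mathcal X$, it follows that
\begin{align*}
\|\mathcal Q(h_1)-\mathcal Q(h_2)\|_{\mathcal Y}\le C\mu(T)\|h_1-h_2\|_{\mathcal X}.
\end{align*}
By Proposition~\ref{prop_lin}, the map~\eqref{fixed} is a contraction of this ball when $T$ is small. Its fixed point $h$ solves $\mathcal E(h)=0$. Since $h$ is small, Lemma~\ref{lem_gauge} shows that this quasilinear system is strictly parabolic. The background and $h(-T)$ are smooth, so $h$ is smooth on $M\times[-T,0)$.

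Pull the solution back as in Lemma~\ref{lem_gauge}, by the flow of $-W$ starting at the identity, and translate time by $T$. The result is a solution of~\eqref{SCF} on $[0,T)$. Its initial symplectic form is $\omega_{-T}=\omega$. Its initial almost complex structure agrees with $\hat J$ outside $U$, because $h(-T)$ is supported in $\{r\le C\sqrt T\}$.

Properties~2 and~3 are invariant under diffeomorphisms, so we check them for $g=\bar g(e^h\cdot,\cdot)$ as $t\to0$. The bound on $\|h\|_{\mathcal X}$ gives $|\Rm(g)|\le C\sigma^{-2}\le C\epsilon^{-2}$. Fix $R>0$. On $\{r\le R\epsilon\}$, the rescaled norms of $h$ and $\tilde u$ are $O(|t|^{\delta/2})$ and $O(\epsilon^2/|t|)$, respectively. After a dilation of the fibres, $\epsilon^{-2}g$ therefore converges to $g_1$ in $C^2$ on compact sets. Interior parabolic estimates make the convergence smooth. Since $\epsilon^2=|t|^\theta$ and $g_1$ is not flat, properties~2 and~3 hold. The curvature blow-up and the uniqueness theorem of~\cite{ST14} imply property~1.
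\end{proof}

\section{The conjecture of Streets and Tian}\label{sec_conj}

We conclude by comparing the existence times just obtained with the number $T^*$ in~\eqref{Tstar}.

\begin{theorem}
Under Hypothesis~\ref{hyp}, there are solutions of~\eqref{SCF} with $\omega(0)=\omega$ whose maximal existence times are less than $T^*$ and arbitrarily small. This applies, for all $n\ge4$ and $d\ge1$, to the hypersurface
\begin{align*}
M_d=\{z_0^d=z_1^d+\dots+z_{n+1}^d\}\subset\mathbb{CP}^{n+1}
\end{align*}
with the restriction of the Fubini--Study form. If $d\ge n+2$, then $T^*=\infty$ for $M_d$.
\end{theorem}

\begin{proof}
Nondegeneracy is an open condition, so $T^*>0$. The number $T^*$ depends only on $\omega$, and the first assertion follows from Theorem~\ref{thm_main}.

The real locus of $M_d$ is the fixed set of an antisymplectic involution. It is therefore Lagrangian. For even $d$, it is the sphere $\{x_1^d+\dots+x_{n+1}^d=1\}$ in the chart $z_0=1$. For odd $d$, replace $z_0$ by $-z_0$. If $x\in\mathbb R^{n+2}$ is not proportional to $(1,\dots,1)$, the polynomial $s\mapsto\sum(x_i+s)^d$ has positive derivative and exactly one real root. Projection from $[1:\dots:1]$ is thus a diffeomorphism from the real locus to $\mathbb{RP}^n$. Hypothesis~\ref{hyp} holds in both cases.

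Finally, $c_1(M_d)$ is $n+2-d$ times the hyperplane class. For $d\ge n+2$, the class $[\omega]-4\pi tc_1(M_d)$ is a positive multiple of $[\omega]$ for all $t\ge0$.
\end{proof}

\begin{remark}
The case $d=1$ is $\mathbb{CP}^n$. When $d=n+2$, the class $[\omega(t)]$ is constant, and the solution starting from the standard complex structure converges to a Ricci-flat K\"ahler metric~\cite{Cao85}. A change of $J$ near the real locus makes the flow singular in finite time. The conjecture therefore cannot be repaired by replacing the cone in~\eqref{Tstar} with a smaller one, such as the set of classes of symplectic forms deformation equivalent to~$\omega$.
\end{remark}

\end{document}
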